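\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\bo}{\mathcal{O}}
\newcommand{\gexp}{\mathtt{exp}}
\newcommand{\ac}{\mathtt{ac}}
\newcommand{\first}{\mathtt{first}}
\newcommand{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\title{Approximating the Smallest Run-Length Grammar\\ within $\bo(\log\log n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest Straight-Line Program (SLP) and the smallest Run-Length SLP (RLSLP) generating a text of length $n$ are NP-hard to compute, and both can be approximated within a factor $\bo(\log n)$. We give a randomized algorithm that, in $\bo(n)$ expected time, builds an RLSLP whose expected size is within a factor $\bo(\log\log n)$ of the smallest. No such bound can be proved by comparing with the size of the Lempel-Ziv parse, as earlier analyses do. Our algorithm resembles the method used to balance SLPs and their generalizations: it cuts a parse into paths and builds new grammars for the symbols that hang from each side of a path. We share those grammars among the paths, and charge their rules directly to an optimal grammar. We then turn to plain SLPs, whose approximation is known to be at least as hard as that of addition chains. We prove a converse: any $\rho$-approximation for addition chains gives an $\bo(\rho+\log\log n)$-approximation for the smallest SLP. In particular, the smallest SLP can be approximated within $\bo(\log\log n)$ on every text whose repetitions have polylogarithmic exponent.
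\end{abstract}

\section{Introduction}

Grammars are among the most useful representations of highly repetitive texts, because many queries can be answered on them without decompression \cite{Nav21}. A \emph{straight-line program (SLP)} is a context-free grammar that generates only the text $T[1\dd n]$. A \emph{run-length SLP (RLSLP)} may also use constant-size rules $A\to B^t$ \cite{NIIBT16}. The sizes $g$ and $g_{rl}$ of the smallest SLP and RLSLP are standard measures of repetitiveness, and many data structures are bounded in terms of them. To build such a structure, however, one must first find a small grammar, and both measures are NP-hard to compute \cite{CLLPPSS05,KIKB24}. Recent exact algorithms for $g$ take superpolynomial time \cite{Chen26}.

Charikar et al.~\cite{CLLPPSS05} and Rytter \cite{Ryt03} approximated $g$ within a factor $\bo(\log(n/g))$, and Je\.z \cite{Jez15} gave a simpler algorithm with the same ratio. For RLSLPs, Kociumaka et al.~\cite{KNP23} build a grammar of size $\bo(\delta\log(n/\delta))$, where $\delta=\bo(g_{rl})$ is the normalized substring complexity. This gives the ratio $\bo(\log(n/g_{rl}))$. We know of no better published ratio for either problem, and two obstacles stand in the way.

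The first is the lack of a good lower bound on the optimum. The guarantees above hold against the size $z$ of the Lempel-Ziv parse, or against smaller measures like $\delta$. But $g_{rl}/z$ can be $\Omega(\log n/\log\log n)$ \cite{BGGP18}, and Bille et al.~\cite{BGJLTZ26} recently showed that $g/z$ can be $\Omega(\log n)$. Their large-alphabet strings are square-free, so the same gap holds for $g_{rl}$. A comparison with $z$ thus cannot give a sublogarithmic ratio, even on square-free texts.

The second obstacle concerns plain SLPs. Charikar et al.~\cite{CLLPPSS05} observed that the problem contains that of finding a shortest addition chain for a set of integers, for which the best ratio known is the $\bo(\log n/\log\log n)$ of Yao \cite{Yao76}. This leaves open whether texts are harder to handle than numbers.

We remove the first obstacle, and show that the second is the only one left above $\log\log n$:
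\begin{enumerate}
\item We approximate the smallest RLSLP within an expected factor $\bo(\log\log n)$, in $\bo(n)$ expected time. In time $\bo(n\log\log n)$ the factor becomes $\bo(\log\log(4+n/g_{rl}))$. This improves exponentially on the previous ratio (Corollary~\ref{cor:rl}).
\item We show that a $\rho$-approximation for addition chains yields an $\bo(\rho+\log\log n)$-approximation for the smallest SLP. The two problems therefore have the same approximability, up to constant factors and an additive $\log\log n$ (Theorem~\ref{thm:slp} and Corollary~\ref{cor:equiv}).
\item We approximate the smallest SLP within $\bo(\log\log n)$, unconditionally, on texts whose repetitions have polylogarithmic exponent (Corollary~\ref{cor:free}).
\end{enumerate}

Our construction resembles the balancing method of Ganardi et al.~\cite{GJL21}, as generalized by Navarro, Olivares, and Urbina \cite{NOU24}. That method cuts a grammar into paths, and builds auxiliary grammars for the two strings of symbols that hang to the left and to the right of each path. The generalization shows that run-length rules, and much richer ones, can be left intact in the process. We use a similar transformation to reduce size instead of height. Our paths come from a locally consistent parse, have length $\bo(\log n)$, and share their auxiliary grammars. The main new step is to prove that each rule of an optimal grammar accounts for only $\bo(\log\log n)$ auxiliary rules.

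Several ingredients are borrowed. The parse is a variant of the signature parsing of Mehlhorn et al.~\cite{MSU97}, with random local minima as in Christiansen et al.~\cite{CEKNP21}. Our cursors and cores follow the context-insensitive decompositions of Alstrup et al.~\cite{ABR00} and the popping of letters in recompression \cite{Jez15}. Our active blocks resemble the marked blocks of block trees \cite{BCGG21}. The idea of paying $\log\log n$ for each change to a path of logarithmic length comes from Tango trees \cite{DHIP07}, which are analyzed against Wilber's bound \cite{Wil89}. A Wilber-type count also underlies the separation in \cite{BGJLTZ26}.

\section{Preliminaries}

Logarithms are in base $2$. We use a RAM with words of $\Theta(\log n)$ bits that can draw uniform random integers.

\subsection{Strings}

The text $T[1\dd n]$, with $n\ge2$, is over the alphabet $[1\dd\sigma]$, all of whose symbols occur in $T$. The \emph{points} of $T$ are the integers $0,\ldots,n$. The \emph{interval} $(x,y]$ spells $T[x+1\dd y]$, and a point $p$ is \emph{strictly inside} it if $x<p<y$. We write $\mu(T)$ for the largest integer $t$ such that $U^t$ is a substring of $T$ for some nonempty $U$.

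\subsection{Straight-Line Programs}

An SLP has one rule for each variable, of the form $A\to a$ (size $1$) or $A\to BC$ (size $2$), and no cyclic dependencies. An RLSLP may also have rules $A\to B^t$ with $t\ge3$ (size $2$). The string derived from $A$ is $\gexp(A)$, and the size $|G|$ of a grammar is the total size of its rules. In the \emph{derivation tree}, a node with rule $A\to B^t$ has $t$ children. We assume that every variable occurs in that tree. Note that $|G|\ge\sigma$.

When building grammars we allow right-hand sides that are arbitrary nonempty strings of variables. They can be brought to the form above in linear time, with a constant-factor increase in size.

\subsection{Addition Chains}\label{sec:chains}

An \emph{addition chain} of length $m$ for a set $F$ of positive integers is a sequence $1=a_0,a_1,\ldots,a_m$ that contains $F$, in which every term after the first is the sum of two earlier terms, possibly the same one twice. The least possible length is $\ac(F)$. A \emph{$\rho$-approximation for addition chains}, where $\rho\ge1$ is a nondecreasing function, receives $F\subseteq[1\dd N]$ and returns in time polynomial in $N$ a chain of expected length at most $\rho(N)\cdot\ac(F)$.

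We use two known results, and only in the corollaries of Section~\ref{sec:slp}. Yao \cite{Yao76} builds in polynomial time a chain of length $\bo(\log N+|F|\log N/\log\log(N+2))$. Since $\ac(F)\ge\max(\log\max F,|F|-1)$, this is an $\bo(1+\log N/\log\log(N+2))$-approximation. Charikar et al.~\cite{CLLPPSS05} consider the string $a^{f_1}\#_1a^{f_2}\#_2\cdots a^{f_k}$ for $F=\{f_1,\ldots,f_k\}$, with distinct separators. They show that it has a grammar of size $\bo(1+\ac(F))$, and that any grammar $G$ for it gives in polynomial time a chain for $F$ of length at most $|G|$.

\section{A Random Parse and Its Cursors}\label{sec:parse}

We define sets of points $\{0,\ldots,n\}=P_0\supseteq P_1\supseteq\cdots$, all containing $0$ and $n$. The intervals between consecutive points of $P_k$ are the \emph{blocks of level $k$}. The \emph{children} of a block of level $k+1$ are the blocks of level $k$ it contains. The \emph{label} of a block of level $0$ is its symbol. The label of a higher block consists of its level and the sequence of labels of its children. Blocks with equal labels thus spell the same string.

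\begin{definition}
Let $P_k=\{b_0<\cdots<b_m\}$. Then $P_{k+1}$ consists of $0$, $n$, and the points that \emph{survive} step $k$.
\begin{itemize}
\item If $k$ is even, a point $b_i$ with $1\le i\le m-1$ survives if the two blocks that meet at $b_i$ have different labels.
\item If $k$ is odd, we draw a uniformly random order on the distinct ordered pairs of labels of adjacent blocks. Let $\pi_i$ be the rank of the pair that meets at $b_i$. A point $b_i$ with $2\le i\le m-2$ survives if $\pi_i<\pi_{i-1}$ and $\pi_i<\pi_{i+1}$.
\end{itemize}
\end{definition}

Let $c_k=1$ for even $k$ and $c_k=2$ for odd $k$. Given the random order, the survival of a point depends only on the labels of the $c_k$ blocks on each side of it. At an odd level adjacent labels differ, so $\pi_i\ne\pi_{i+1}$. To \emph{condition on level $k$} means to fix the random orders of all the steps before step $k$.

\begin{definition}
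For $b_i\in P_k$, let $R_k(b_i)$ be the first point of $P_{k+1}$ that is at least $b_{\min(i+c_k,m)}$, and let $L_k(b_i)$ be the last one that is at most $b_{\max(i-c_k,0)}$. The \emph{forward slice} of $u\in P_k$ is $(u,R_k(u)]$, and its \emph{backward slice} is $(L_k(u),u]$.
\end{definition}

We compare slices as sequences of labels of level $k$. At an even level, the forward slice of $u$ is the longest run $X^j$ of equal labels that starts at $u$. The \emph{weight} of a nonempty run at an even level is $1$. The weight of a sequence of blocks at an odd level is its length.

The maps $R_k$ and $L_k$ are monotone. All the definitions in this section are symmetric under reversal, so each statement has a mirror image, which we use without further proof.

\begin{lemma}\label{lem:basic}
The parse has the following properties.
\begin{enumerate}
\item[(a)] An even level $k$ has at most $\max(1,n/2^{k/2})$ blocks.
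\item[(b)] No point of $P_{k+1}$ is strictly inside a slice of an even level $k$, and at most one is strictly inside a slice of an odd level $k$.
\item[(c)] Let $u\le v$ in $P_k$ be $d$ blocks apart, and let $R_k(u)$ and $R_k(v)$ be $d'$ blocks apart at level $k+1$. Then $d'\le d$. If $k$ is odd, then $d'\le\lceil d/2\rceil$ and, conditioned on level $k$, $\E[d']\le d/2$.
\item[(d)] Conditioned on an odd level $k$, the forward slice of a given point has at least $2t+2$ blocks with probability at most $2^{1-t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In an odd step no two consecutive points survive, and neither do $b_1$ and $b_{m-1}$. So every resulting block has at least two children, unless $m=1$. This gives (a). Claim (b) is immediate from the definition of $R_k$.

For (c), let $u=b_i$. Then $d'$ is the number of points of $P_{k+1}$ in $[R_k(u),R_k(v))$. These are the surviving points with index in $[\min(i+c_k,m),\min(i+d+c_k,m))$, a range of at most $d$ consecutive points other than $0$ and $n$. In an odd step no two consecutive ones survive, and each survives with probability at most $1/2$.

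For (d), if the slice of $b_i$ has at least $2t+2$ blocks, then $\pi_{i+1},\ldots,\pi_{i+2t+1}$ has no interior local minimum. Hence its first $t+1$ terms increase or its last $t+1$ terms decrease. Each of these events has probability at most $1/(t+1)!\le2^{-t}$.
\end{proof}

The next lemma is what makes two nearby points behave alike at higher levels.

\begin{lemma}\label{lem:meet}
Let $\kappa$ be a random level such that the event $\kappa=k$ is determined by level $k$. Let $u,v\in P_\kappa$ be determined by level $\kappa$ and at most $9$ blocks apart. If we apply $R_\kappa,R_{\kappa+1},\ldots$ to both, their images coincide after $\bo(1)$ steps in expectation, and remain equal.
\end{lemma}

\begin{proof}
Among $2j$ consecutive steps, $j$ are odd. By Lemma~\ref{lem:basic}(c), the expected distance after them is at most $9\cdot2^{-j}$. This bounds the probability that the images differ, and its sum over $j$ is $\bo(1)$.
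\end{proof}

\begin{definition}
The \emph{cursors} of a point $x$ are
\[
r_0(x)=\min(x+1,n),\quad r_{k+1}(x)=R_k(r_k(x)),\qquad
l_0(x)=\max(x-1,0),\quad l_{k+1}(x)=L_k(l_k(x)).
\]
The \emph{zone} of $x$ at level $k$ is $Z_k(x)=(l_k(x),r_k(x)]$. An interval $(x,y]$ is \emph{alive} at level $k$ if $r_k(x)<l_k(y)$, and \emph{dead} otherwise. Its \emph{core} at level $k$ is $(r_k(x),l_k(y)]$ if it is alive, and empty otherwise.
\end{definition}

Cursors are monotone in $x$ and move away from $x$ as $k$ grows. So a dead interval stays dead, and an interval that contains an alive one is alive. Alive intervals have length at least $3$.

\begin{lemma}\label{lem:zone}
Every zone $Z_k(x)$ has at most $9$ blocks of level $k$.
\end{lemma}

\begin{proof}
Let $Z_k(x)$ have $s$ blocks. The points of $P_{k+1}$ strictly inside $Z_{k+1}(x)$ are among $s+2c_k-1$ consecutive points of $P_k$. So $Z_{k+1}(x)$ has at most $s+2$ blocks if $k$ is even, and at most $\lceil(s+3)/2\rceil+1$ if $k$ is odd. By induction, $s\le7$ at even levels and $s\le9$ at odd levels.
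\end{proof}

\begin{lemma}\label{lem:cons}
Let $(x,y]$ and $(x+d,y+d]$ spell the same string, and let $(x,y]$ be alive at level $k$. Then, for all $i\le k$, we have $r_i(x+d)=r_i(x)+d$ and $l_i(y+d)=l_i(y)+d$, and the two cores at level $i$ have the same sequence of labels. For $i<k$, the forward slices of $r_i(x)$ and $r_i(x+d)$ are equal.
\end{lemma}

\begin{proof}
The case $i=0$ is clear. Assume the claim for some $i<k$, and let $u_0<\cdots<u_m$ be the points of $P_i$ from $r_i(x)$ to $l_i(y)$. For $c_i\le j\le m-c_i$, the survival of $u_j$ depends only on the labels in the core, so $u_j$ survives if and only if $u_j+d$ does. Since $r_{i+1}(x)<l_{i+1}(y)$, these two points are the first and the last surviving $u_j$ in that range. The same then holds for their copies. The blocks of level $i+1$ between them have the same children in both intervals, and the forward slice lies within the core of level $i$.
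\end{proof}

\section{Compressing the Paths of the Parse}\label{sec:alg}

We now describe the algorithm. It has one parameter $h\ge2$, a power of two, and computes the levels $0,\ldots,h$ of the parse. We will prove the following result.

\begin{theorem}\label{thm:main}
Given $T$ and $h$, the algorithm builds an RLSLP $H$ generating $T$ in $\bo(n+h)$ expected time. If $G$ is any RLSLP generating $T$ and $2^{h/2}\ge n/|G|$, then $\E|H|=\bo(|G|\log h)$.
\end{theorem}

Before the proof, let us see how to choose $h$.

\begin{corollary}\label{cor:rl}
We can build an RLSLP for $T$ of expected size $\bo(g_{rl}\log\log n)$ in $\bo(n)$ expected time, and one of expected size $\bo(g_{rl}\log\log(4+n/g_{rl}))$ in $\bo(n\log\log n)$ expected time.
\end{corollary}

\begin{proof}
For the first claim, use the least power of two $h\ge2\log n$. For the second, try all the powers of two up to that one and keep the smallest grammar. The least $h\ge2$ with $2^{h/2}\ge n/g_{rl}$ is among those tried.
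\end{proof}

The output always generates $T$. By Markov's inequality, the best of $\bo(\log n)$ runs meets the size bound with high probability. Its height can then be made $\bo(\log n)$, within the same asymptotic size, by the balancing theorem for RLSLPs \cite{NOU24}.

\subsection{Active Blocks}

A block is \emph{new} if no block to its left has the same label. We expand the new blocks and a margin around them, and represent the rest by their labels.

\begin{definition}
A block of level $0$ is \emph{active} if it is new or is the last one. A block of level $k+1$ \emph{inherits} if it lies in $(L_k(u),R_k(v)]$ for some active block $(u,v]$ of level $k$. It is \emph{active} if it inherits or is new. A \emph{seed} is a new block of positive level that does not inherit.
\end{definition}

The parent of an active block inherits, so all its ancestors are active. In particular, the first and last blocks of every level are active. The \emph{leaves} are the active blocks of level $0$, the inactive blocks of levels below $h$ whose parent is active, and the inactive blocks of level $h$. The leaves partition $T$, and an active block of level $k\in[1\dd h]$ is a union of leaves of levels below $k$.

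\subsection{Paths and Staircases}

A \emph{gap} of level $k$ is a maximal interval $(u,v]$ made of inactive blocks of level $k$. It satisfies $0<u<v<n$. By monotonicity, the blocks of level $k+1$ that do not inherit are exactly those in the intervals $(R_k(u),L_k(v)]$, over the gaps $(u,v]$ with $R_k(u)<L_k(v)$.

\begin{definition}
A gap $(u,v]$ of level $k<h$ is \emph{regular} if $R_k(u)<L_k(v)$ and it contains no seed of level $k+1$. Otherwise it is \emph{irregular}.
\end{definition}

A regular gap $(u,v]$ splits into three parts: the forward slice of $u$, the gap $(R_k(u),L_k(v)]$ of level $k+1$, and the backward slice of $v$. Both slices consist of leaves.

\begin{example}
Let a gap of an even level have labels $\mathtt{aaabcdd}$. Its two slices are $\mathtt{a}^3$ and $\mathtt{d}^2$. If the parents of $\mathtt{b}$ and $\mathtt{c}$ are not new, the gap is regular, and those two parents form a gap of the next level.
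\end{example}

A \emph{path} is a maximal sequence of nested regular gaps at consecutive levels. Its forward slices, by increasing level, form an interval of $T$, and so do its backward slices, by decreasing level. We call these intervals the \emph{forward} and \emph{backward staircases} of the path. They play the role of the left and right strings of a path in \cite{GJL21,NOU24}.

In an irregular gap $(u,v]$ of level $k$, we group the leaves of level $k$ into \emph{scraps}. These are the part of the forward slice of $u$ that lies in the gap, the remaining part of the backward slice of $v$ that lies in the gap, and the children of each seed of level $k+1$ in the gap. At an even level every nonempty scrap is a run. It is a whole slice, the children of a seed, or the whole gap.

\subsection{The Grammar}

A \emph{window} is a range of levels $[a2^j,(a+1)2^j)\subseteq[0,h)$, for integers $a,j\ge0$. Every level belongs to $1+\log h$ windows, and every range of levels is a disjoint union of at most $2\log h$ windows. If a staircase has a slice at every level of a window $W$, the tuple of those slices is its \emph{section} at $W$. Two sections are the same if they agree in direction, window, and slices.

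The grammar $H$ has a start variable and the following other variables.
\begin{enumerate}
\item A variable $[X]$ for each distinct label $X$ of a leaf. If $X$ has level $0$, its rule is a terminal rule. Otherwise we \emph{mark} the new block with label $X$, and give the rule below.
\item A variable with rule $[X]^j$ for each distinct run $X^j$ that is a staircase slice or a scrap at an even level. We call these the \emph{power rules}.
\item Variables for all the prefixes and suffixes of each distinct staircase slice at an odd level. Each one extends a shorter one by a variable $[X]$.
\item A variable for each distinct section with $|W|\ge2$, whose rule concatenates the sections at the two halves of $W$. A section with $|W|=1$ is a slice, and has a variable already.
\end{enumerate}

Cut the staircases at the endpoints of the marked blocks. We call \emph{chunks} the resulting fragments, the scraps of even levels, and each of the remaining leaves. The rule of $[X]$ lists, from left to right, the maximal marked proper descendants of its marked block and the chunks of that block that lie outside them. The start rule does the same for all of $T$. A marked block with label $Y$ is written as $[Y]$, and the next proof shows how to write chunks.

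\begin{lemma}\label{lem:size}
Let $n_p$ be the number of paths, $n_\ell$ that of distinct labels of leaves, $n_s$ that of distinct sections, and $n_h$ that of blocks of level $h$. Let $w$ be the total weight of the distinct staircase slices and of all the scraps. Then $H$ is an RLSLP generating $T$, it can be built in $\bo(n+h)$ expected time, and
\[
|H|=\bo\big((n_p+n_\ell)\log h+n_s+n_h+w\big).
\]
\end{lemma}

\begin{proof}
Marked blocks are active, so they are unions of leaves. Suppose an endpoint $p$ of a marked block is strictly inside a staircase slice or a scrap of level $k$. The marked block has level above $k$, since otherwise it would lie within one of the inactive blocks of that slice or scrap. Hence $p\in P_{k+1}$. So no run of an even level is cut, and by Lemma~\ref{lem:basic}(b) a slice of an odd level is cut at most once. In particular, every marked block is a union of chunks.

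A fragment of a staircase thus consists of whole slices at consecutive levels, possibly preceded by a suffix of a slice and followed by a prefix of a slice. It can be written with $\bo(\log h)$ variables of types 2--4. Every other chunk is written with one variable. The rule of a label of level $k$ depends only on labels of lower levels. So $H$ is acyclic, and by induction each $[X]$ derives the string spelled by $X$.

Every chunk and every marked block is listed in exactly one rule. There are at most $2n_p+2n_\ell$ fragments, and at most $w+n_h+\sigma+1$ other chunks, with $\sigma\le n_\ell$. The rules of types 2 and 3 have size $\bo(w)$, and those of type 4 have size $\bo(n_s)$.

By Lemma~\ref{lem:basic}(a) there are $\bo(n+h)$ blocks in total. We give integer names to labels, pairs, and slices using tries with hashing. The maps $R_k$ and $L_k$, the active blocks, and the gaps are found by scanning each level. A staircase with $j$ slices has fewer than $2j$ sections, and each is named from its two halves in $\bo(1)$ expected time. Since there are at most $n$ leaves, the time bound follows.
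\end{proof}

\section{Comparing with an Optimal Grammar}\label{sec:analysis}

Throughout this section we fix an RLSLP $G$ generating $T$, with $2^{h/2}\ge n/|G|$. The algorithm does not know $G$, and $G$ does not depend on the random orders. We first show that the cursors of $\bo(|G|)$ points defined by $G$ produce few distinct sections. We then show that the staircases almost always follow those cursors.

\subsection{Pieces and Links}

For each variable $A$ of $G$, let $(x_A,w_A]$ be the interval of its leftmost node in the derivation tree. Unless $A$ has a terminal rule, let $(x_A,y_A]$ and $(y'_A,w_A]$ be the intervals of the first and last children of that node. Let $Q=\{0=q_0<q_1<\cdots\}$ be the set of all these endpoints; its last point is $n$. The intervals $(q_j,q_{j+1}]$ are the \emph{pieces}. The \emph{links} are the pieces and the intervals $(x_A,y_A]$ and $(y'_A,w_A]$. There are $\bo(|G|)$ links.

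\begin{lemma}\label{lem:pieces}
Every piece spells a string that is both a prefix and a suffix of $\gexp(A)$ for some variable $A$, and is equal to $\gexp(A)$ if $G$ is an SLP. If its length is more than $1$, this string has an occurrence that starts earlier in $T$.
\end{lemma}

\begin{proof}
Call a node \emph{leftmost} if it is the leftmost node of its variable. The parent of a leftmost node is leftmost. Take a lowest leftmost node that contains the piece, and let $A$ be its variable. If $A$ has a terminal rule we are done. Otherwise the piece lies in an interval $J$ that is the first child, the last child, or, for a rule $A\to B^t$, the interval $(y_A,y'_A]$ between them.

No child of this node that lies in $J$ is leftmost, and hence neither are its descendants. So no point of $Q$ is strictly inside $J$, and the piece is $J$. It spells either the expansion of a node that is not leftmost, or $\gexp(B)^{t-2}$. The latter is a prefix and a suffix of $\gexp(A)$, and also occurs at $x_A<y_A$.
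\end{proof}

\begin{definition}
A level $k<h$ is \emph{forward-critical} for a link $(x,y]$ if $r_k(x)<r_k(y)$ and the link is dead at level $k+1$. It is \emph{backward-critical} if $l_k(x)<l_k(y)$ and the link is dead at level $k+1$. We write $K$ for the number of critical triples (link, level, direction).
\end{definition}

\begin{lemma}\label{lem:critical}
For each link $(x,y]$, the expected number of forward-critical levels $k$ is $\bo(1)$, and so is the expected total weight of the forward slices of $r_k(x)$ at those levels. In particular, $\E[K]=\bo(|G|)$.
\end{lemma}

\begin{proof}
Let $D_k$ be the number of blocks of level $k$ in $(r_k(x),r_k(y)]$, and let $\kappa$ be the first level at which the link is dead. Then $r_\kappa(x)\ge l_\kappa(y)$, so $D_\kappa\le9$ by Lemma~\ref{lem:zone}. A forward-critical level has $k\ge\kappa-1$ and $D_k\ge1$, so Lemma~\ref{lem:meet} gives the first claim. This also bounds the weight at even levels.

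Now condition on an odd level $k$ with $D_k\ge1$. Let $\xi$ and $\xi'$ be the numbers of blocks in the forward slice of $r_k(x)$ and in the backward slice of $l_k(y)$. If $k$ is forward-critical, then $r_{k+1}(x)\ge l_{k+1}(y)$, and so $D_k\le\xi+\xi'+9$. The weight contributed by level $k$ is therefore always at most $\xi(\xi+\xi'+9)/D_k$. By Lemma~\ref{lem:basic}(d), $\xi$ and $\xi'$ have bounded second moments, so this has conditional expectation $\bo(1/D_k)$.

It remains to sum $1/D_k$ over the odd levels with $D_k\ge1$. By Lemma~\ref{lem:basic}(c), $D_k$ never grows, and while it is at least $2$ each odd step multiplies it by at most $2/3$. Those terms sum to $\bo(1)$. Once $D_k=1$, each odd step makes it $0$ with probability at least $1/2$, which gives at most two more terms in expectation.
\end{proof}

\subsection{Counting Sections}

For a point $x$ and a window $W$, let $s_W(x)$ be the tuple of the forward slices of $r_i(x)$ for $i\in W$. The following lemma is the heart of the analysis.

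\begin{lemma}\label{lem:charge}
Let $W=[k,k')$ be a window, and let $q\in Q$ satisfy $r_k(q)<n$. Then $s_W(q)=s_W(x)$ for some link $(x,y]$ that has a forward-critical level in $W$.
\end{lemma}

\begin{proof}
It suffices to find a link $(x,y]$ such that
\begin{equation}\label{eq:link}
s_W(x)=s_W(q),\qquad r_k(x)<r_k(y),\qquad (x,y]\text{ is dead at level }k'.
\end{equation}
Indeed, take the least $i\in W$ such that the link is dead at level $i+1$. If $i=k$, then $i$ is forward-critical. If $i>k$, the link is alive at level $i$, so $r_i(x)<l_i(y)\le r_i(y)$ and $i$ is forward-critical too.

Let $q_j$ be the last point of $Q$ with $r_k(q_j)=r_k(q)$. Then $q_j<n$, $s_W(q_j)=s_W(q)$, and $r_k(q_j)<r_k(q_{j+1})$. If the piece $(q_j,q_{j+1}]$ is dead at level $k'$, it satisfies~\eqref{eq:link}. Otherwise, by Lemmas~\ref{lem:pieces} and~\ref{lem:cons}, there is a variable $A$ such that $(x_A,w_A]$ is alive at level $k'$ and $s_W(x_A)=s_W(q)$.

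Choose such an $A$ with the shortest expansion. Its rule is $A\to BC$ or $A\to B^t$, since alive intervals have length at least $3$. We claim that the link $(x_A,y_A]$ satisfies~\eqref{eq:link}. It is dead at level $k'$, because otherwise Lemma~\ref{lem:cons} would make $B$ a shorter choice.

Suppose that $r_k(x_A)=r_k(y_A)$. The two cursors then agree at all later levels, so $(y_A,w_A]$ is alive at level $k'$ and $s_W(y_A)=s_W(q)$. If $A\to BC$, Lemma~\ref{lem:cons} makes $C$ a shorter choice. If $A\to B^t$, the string spelled by $(y_A,w_A]$ also occurs starting at $x_A$, and Lemma~\ref{lem:cons} gives $r_k(x_A)=r_k(y_A)-|\gexp(B)|$. Both cases are contradictions, so $r_k(x_A)<r_k(y_A)$.
\end{proof}

The mirror statement follows in the same way, using suffixes in Lemma~\ref{lem:pieces} and the links $(y'_A,w_A]$. We call \emph{$Q$-slices} the forward slices of the points $r_k(q)$ and the backward slices of the points $l_k(q)$, for $q\in Q$ and $k<h$. We call \emph{$Q$-sections} the tuples $s_W(q)$ and their mirror images, when their slice at the lowest level of $W$ is nonempty.

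\begin{corollary}\label{cor:sections}
There are at most $K(1+\log h)$ distinct $Q$-sections. The expected total weight of the distinct $Q$-slices is $\bo(|G|)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:charge}, a $Q$-section is determined by a critical triple and a window that contains its level. For the second claim, apply Lemma~\ref{lem:charge} with $|W|=1$, and then Lemma~\ref{lem:critical}.
\end{proof}

\subsection{Locating the Active Blocks}

By monotonicity, at each level the cores of the pieces are disjoint from the zones of the points of $Q$. Together, the cores and the zones cover $T$.

\begin{lemma}\label{lem:inzone}
Every active block of level $k$ lies in $Z_k(q)$ for some $q\in Q$.
\end{lemma}

\begin{proof}
A block outside those zones lies in the core of an alive piece. That piece has an earlier occurrence by Lemma~\ref{lem:pieces}, so the block is not new by Lemma~\ref{lem:cons}. The last block of level $0$ lies in $Z_0(n)$. Finally, if $(u,v]$ lies in $Z_k(q)$, then $(L_k(u),R_k(v)]$ lies in $Z_{k+1}(q)$, which handles inheriting blocks by induction.
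\end{proof}

\begin{definition}
A pair $(q,k)$, with $q\in Q$ and $k<h$, is \emph{transient} if $Z_k(q)$ contains an inactive block of level $k$ and $Z_{k+1}(q)$ contains an active block of level $k+1$. We write $M$ for the number of transient pairs.
\end{definition}

\begin{lemma}\label{lem:transient}
It holds that $\E[M]=\bo(|G|)$.
\end{lemma}

\begin{proof}
If all the blocks of level $k$ in a nonempty interval $(u,v]$ are active, then all the blocks of level $k+1$ in $(L_k(u),R_k(v)]$ inherit. Fix $q$, and let $\kappa$ be the first level at which its zone contains an active block, say $(u,v]$ is the leftmost one. Move $u$ with the maps $L_k$ and $v$ with the maps $R_k$. The blocks between them stay active.

By Lemmas~\ref{lem:zone} and~\ref{lem:meet}, $u$ joins $l_k(q)$ and $v$ joins $r_k(q)$ after $\bo(1)$ expected steps. From then on the whole zone is active. Since transient pairs $(q,k)$ have $k\ge\kappa-1$, their expected number is $\bo(1)$.
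\end{proof}

For a gap $(u,v]$ of level $k<h$, we call $u$ \emph{exceptional} if it is not of the form $r_k(q)$ with $q\in Q$, and $v$ exceptional if it is not of the form $l_k(q)$. The slice that starts or ends there is then called exceptional too. Every other slice of a gap is a $Q$-slice.

\begin{lemma}\label{lem:counts}
The total number of seeds, exceptional endpoints, irregular gaps, scraps, and paths is $\bo(|G|+M)$.
\end{lemma}

\begin{proof}
A seed of level $k+1$ lies in some $Z_{k+1}(q)$. If all of $Z_k(q)$ were active, the seed would inherit. So $(q,k)$ is transient, and there are at most $9M$ seeds by Lemma~\ref{lem:zone}.

Let $u$ be an exceptional left endpoint at level $k$. The active block that ends at $u$ lies in some $Z_k(q)$, and $u<r_k(q)$. So the inactive block that starts at $u$ lies in $Z_k(q)$ too, and $(q,k)$ is transient. With the mirror case, there are at most $18M$ exceptional endpoints.

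The gaps form a forest, where the parent of a gap of level $k+1$ is the gap of level $k$ containing it. There are at most $\sigma\le|G|$ roots. A gap with $s$ seeds of the next level has at most $s+1$ children, so at most $|G|+9M$ gaps are childless. An irregular gap is childless or contains such a seed, so there are $\bo(|G|+M)$ of them. One with $s$ seeds has at most $s+2$ scraps. Finally, every path starts at a root or at a child of an irregular gap.
\end{proof}

\subsection{Adding Up the Sizes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We bound the terms of Lemma~\ref{lem:size}. By Lemma~\ref{lem:basic}(a), $n_h\le|G|$. By Lemmas~\ref{lem:transient} and~\ref{lem:counts}, $\E[n_p]=\bo(|G|)$.

\emph{Labels.} The leaves of level $h$ and the active leaves of level $0$ number $\bo(|G|)$. Any other leaf, of level $k$, has an active parent, which lies in some $Z_{k+1}(q)$. Either the leaf lies in $Z_k(q)$, and then $(q,k)$ is transient, or it lies in a $Q$-slice. The first case covers at most $9M$ leaves. In the second, a slice has no more distinct labels than its weight. By Corollary~\ref{cor:sections}, $\E[n_\ell]=\bo(|G|)$.

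\emph{Sections.} Consider the section of a forward staircase at $W=[k,k')$, and let $u$ be the left endpoint of its gap of level $k$. The next left endpoints are $R_k(u)$, $R_{k+1}(R_k(u))$, and so on. If $u=r_k(q)$, the section is therefore the $Q$-section $s_W(q)$. Otherwise $u$ is exceptional, and each exceptional endpoint accounts for at most $1+\log h$ sections. Backward staircases are symmetric. Hence $n_s\le(K+18M)(1+\log h)$, and $\E[n_s]=\bo(|G|\log h)$.

\emph{Weights.} The distinct $Q$-slices have expected weight $\bo(|G|)$. We call \emph{items} the exceptional slices and the scraps. There are $\bo(|G|+M)$ items, and those of even levels have weight at most $1$.

An item of an odd level $k$ comes from an endpoint of a gap or from a seed. By Lemma~\ref{lem:inzone} there is a $q\in Q$ such that the endpoint lies in $[l_k(q),r_k(q)]$, or the seed lies in $Z_{k+1}(q)$. In both cases the item lies in $Z_{k+1}(q)$, and we assign it to $(q,k)$. By Lemma~\ref{lem:zone}, each pair receives $\bo(1)$ items.

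Let $Y_{q,k}$ be the number of blocks of level $k$ in $Z_{k+1}(q)$, and let $\theta=9+4\log h$. The total weight of the items of odd levels is then
\[
\bo\Big(\theta\,(|G|+M)+\sum_{q\in Q}\ \sum_{k<h\text{ odd}}\max(0,Y_{q,k}-\theta)\Big).
\]
Now $Y_{q,k}$ is at most $9$ plus the lengths of two slices. By Lemma~\ref{lem:basic}(d), the expected excess of each length over $2\log h$ is $\bo(1/h)$. The double sum thus has expectation $\bo(|G|)$, and $\E[w]=\bo(|G|\log h)$.

Substituting in Lemma~\ref{lem:size} gives $\E|H|=\bo(|G|\log h)$.
\end{proof}

\section{Revisiting Plain SLPs}\label{sec:slp}

The only run-length rules in $H$ are the power rules. For a label $X$, let $F_X$ be the set of exponents of its power rules. An addition chain of length $m$ for $F_X$ replaces all of them by $m$ binary rules. We show that short chains exist whenever $T$ has a small SLP.

\begin{lemma}\label{lem:chains}
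If $G$ is an SLP generating $T$, then $\sum_X\ac(F_X)=\bo(|G|+K+M)$.
\end{lemma}

\begin{proof}
We make runs \emph{available} one at a time. Single labels and the empty run are available from the start, and one \emph{addition} makes $X^{i+j}$ available from $X^i$ and $X^j$. It suffices to make the runs of all the power rules available with $\bo(|G|+K+M)$ additions.

Fix an even level $k<h$. Let $\first(x,y)$ be the longest run at the start of the core of $(x,y]$, which is empty if the core is. By Lemma~\ref{lem:cons}, it depends only on the string spelled by $(x,y]$.

We use the following observation twice. Let $(x,y]$ be a link, and let $p\in P_k$ satisfy $p\ge l_k(y)$. For a point $a$, let $f_p(a)$ be the longest run at the start of $(r_k(a),p]$, empty if $r_k(a)\ge p$. There are three cases.
\begin{itemize}
\item The link is alive at level $k+1$. Then the run that starts at $r_k(x)$ ends at $r_{k+1}(x)<l_k(y)$, so $f_p(x)=\first(x,y)$.
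\item It holds that $r_k(x)=r_k(y)$. Then $f_p(x)=f_p(y)$.
\item Level $k$ is forward-critical for the link. The interval $(r_k(x),p]$ consists of the core, at most $9$ blocks of $Z_k(y)$, and $(r_k(y),p]$, any of which may be empty. So $f_p(x)$ consists of $\first(x,y)$, at most $9$ labels, and possibly $f_p(y)$.
\end{itemize}
Thus, if $\first(x,y)$ and $f_p(y)$ are available, then $f_p(x)$ costs $\bo(1)$ additions in the critical case and none otherwise.

\emph{Variables.} Process the rules $A\to BC$ by increasing length of expansion, with the link $(x_A,y_A]$ and $p=l_k(w_A)$. Here $\first(x_A,y_A)=\first(x_B,w_B)$ and $f_p(y_A)=\first(x_C,w_C)$ are available, and we obtain $f_p(x_A)=\first(x_A,w_A)$. Variables with terminal rules have empty cores. By Lemma~\ref{lem:pieces}, the first run of the core of every piece is now available.

\emph{$Q$-slices.} Process the pieces from right to left, with $p=n$. The run $f_n(q)$ is the forward slice of $r_k(q)$, and $f_n(n)$ is empty. So all the forward $Q$-slices become available. The mirror process handles the backward ones. Over all the levels, these two stages take $\bo(K)$ additions.

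\emph{Other slices and seeds.} The left endpoint of a gap lies in some $[l_k(q),r_k(q)]$. Its forward slice consists of at most $9$ labels, possibly followed by the forward slice of $r_k(q)$. Right endpoints are symmetric. The children of a seed form a maximal run within some $Z_{k+1}(q)$, which consists of at most $9$ labels and at most two $Q$-slices. So each exceptional slice, and each scrap that is a whole slice or comes from a seed, costs $\bo(1)$ additions. By Lemma~\ref{lem:counts} the total is $\bo(|G|+M)$.

\emph{Whole gaps.} The remaining scraps are irregular gaps that form a single run. The text is partitioned into $Z_k(0)$ and the \emph{stretches} $(r_k(q_j),r_k(q_{j+1})]$. Each stretch is the core of a piece followed by at most $9$ blocks. An endpoint of the gap touches an active block, so by Lemma~\ref{lem:inzone} it is not strictly inside a core. Hence every core that meets the gap lies within it, is a single run, and is available.

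Let the gap contain $c$ nonempty stretches. It meets at most two others, so it costs $\bo(1+c)$ additions. If the nonempty stretch of $(q_j,q_{j+1}]$ lies in the gap, then $r_{k+1}(q_j)\ge r_k(q_{j+1})\ge l_{k+1}(q_{j+1})$, so level $k$ is forward-critical for that piece. The gaps of a level are disjoint, so the values $c$ sum to at most $K$ over all the levels. The total cost is $\bo(|G|+M+K)$.
\end{proof}

\begin{theorem}\label{thm:slp}
Given a $\rho$-approximation for addition chains, we can build in expected polynomial time an SLP for $T$ of expected size
\[
\bo\big(g\cdot(\log\log(4+n/g)+\rho(\mu(T)))\big).
\]
\end{theorem}

\begin{proof}
For each $h$ tried in Corollary~\ref{cor:rl}, build $H$, approximate a chain for every nonempty $F_X$, and use it to replace the power rules of $X$. Return the smallest SLP obtained.

Let $G$ be a smallest SLP, and consider the least $h\ge2$ with $2^{h/2}\ge n/g$. Since $G$ is also an RLSLP, Theorem~\ref{thm:main} gives $\E|H|=\bo(g\log h)$. A run $X^j$ spells a $j$-th power that occurs in $T$, so $F_X\subseteq[1\dd\mu(T)]$. By Lemmas~\ref{lem:chains}, \ref{lem:critical}, and~\ref{lem:transient}, the chains have expected total length $\bo(g\,\rho(\mu(T)))$.
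\end{proof}

Yao's algorithm makes the result unconditional.

\begin{corollary}\label{cor:free}
The smallest SLP for $T$ can be approximated in expected polynomial time within an expected factor $\bo(\log\log n+\log\mu/\log\log(\mu+2))$, where $\mu=\mu(T)$. This factor is $\bo(\log\log n)$ whenever $\mu=\log^{\bo(1)}n$, and in particular on square-free and cube-free texts.
\end{corollary}

Finally, we combine the theorem with the reduction in the opposite direction.

\begin{corollary}\label{cor:equiv}
Let $\rho$ be nondecreasing, with $\rho(n)=\Omega(\log\log n)$ and $\rho(n^2)=\bo(\rho(n))$. The smallest SLP has a randomized polynomial-time $\bo(\rho)$-approximation if and only if addition chains have one.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:slp}, since $\mu(T)\le n$. For the other, use the reduction of Charikar et al.\ stated in Section~\ref{sec:chains}. Its string has length at most $N(N+1)$, and $\rho(N(N+1))=\bo(\rho(N))$.
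\end{proof}

\section{Conclusions}

We have shown that the smallest RLSLP can be approximated within $\bo(\log\log n)$ in linear expected time. The algorithm rebuilds the strings that hang from the paths of a parse, as the balancing method of \cite{GJL21,NOU24} does, and shares the resulting rules among all the paths. The analysis charges those rules to an optimal grammar, so it is not limited by the logarithmic gap between grammars and Lempel-Ziv parses. For plain SLPs, any further loss is due to addition chains alone.

Several questions remain. We do not know whether the smallest RLSLP has a constant-factor approximation. Our factor $\log h$ comes from splitting the levels into fixed windows, much as Tango trees use a fixed reference tree, so an improvement may require windows that adapt to the text. We also do not know how to obtain our ratio deterministically, since Lemma~\ref{lem:meet} relies on the random orders. Finally, it would be interesting to find similar guarantees for richer grammars that can be balanced, such as the iterated SLPs of \cite{NOU24}.

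\end{document}
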